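\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Admissible solutions of active scalar equations]{Global admissible weak solutions of inviscid active scalar equations for all bounded data}
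\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider inviscid active scalar equations on the torus given by a smooth multiplier of order zero with non-degenerate even part, such as the incompressible porous media equation. We prove that every bounded initial datum has a global bounded weak solution which conserves a prescribed convex Casimir. For positive data this can be the Boltzmann entropy, or the $L^p$ norm for any given $p\in(1,\infty)\setminus\{2\}$. These solutions agree with the Lipschitz solution as long as the latter exists. Combined with Resnick's theorem for odd multipliers, this gives a class with both global existence and weak-strong uniqueness for every smooth zero-order multiplier in two dimensions. The proof turns a merely measurable limit of approximate solutions into a strict subsolution, without changing the datum or exceeding its Casimir, and concludes by convex integration.
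\end{abstract}

\maketitle

\section{Introduction and main results}

We study a scalar $\theta(t,x)$ on the torus $\T^d=\R^d/\Z^d$, $d\geq2$, carried by an incompressible velocity which it generates itself:
\begin{equation}\label{AS}\tag{AS}
\partial_t\theta+\dv(\theta u)=0,\qquad u=T\theta,\qquad\theta|_{t=0}=\theta_0 .
\end{equation}
The operator $T$ is a Fourier multiplier which annihilates constants. Its symbol $m:\R^d\setminus\{0\}\to\mathbb{C}^d$ is smooth and $0$-homogeneous, with $m(-\xi)=\overline{m(\xi)}$ and $\xi\cdot m(\xi)=0$. Thus $\re m$ is the even part of $m$. The two basic planar examples are the surface quasi-geostrophic equation (\textbf{SQG}), whose symbol is odd, and the incompressible porous media equation (\textbf{IPM}), whose symbol is even:
$$
m_{\mathrm{SQG}}(\xi)=i\,\frac{(-\xi_2,\xi_1)}{|\xi|},\qquad
m_{\mathrm{IPM}}(\xi)=\frac{(\xi_1\xi_2,-\xi_1^2)}{|\xi|^2}.
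$$
We shall work under the non-degeneracy condition of Isett and Vicol \cite{IV}:
\begin{equation}\label{ND}\tag{ND}
\text{the vectors }\re m(\xi),\ \xi\neq0,\text{ span }\R^d.
\end{equation}
It holds for IPM in every dimension. For $d=2$ it holds whenever $m$ is not odd, since then $\re m(\xi)$ is non-zero and orthogonal to $\xi$ on an open set of directions.

A \textbf{weak solution} is a function $\theta\in L^\infty(\R_+\times\T^d)$ such that
$$
\iint(\theta\,\partial_t\phi+\theta\,T\theta\cdot\nabla\phi)\dif x\dif t+\int\theta_0\,\phi(0)\dif x=0,\qquad\forall\phi\in C_c^\infty([0,\infty)\times\T^d).
$$
We always take its weakly* continuous representative in time. Adding a constant to $\theta$ does not change the equation, so there is no loss in assuming that the bounded datum satisfies
\begin{equation}\label{datum}
0<a\leq\theta_0\leq b .
\end{equation}
Classical solutions conserve all the \textbf{Casimirs} $\int\eta(\theta)\dif x$. We fix one of them, with
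\begin{equation}\label{C}\tag{C}
\eta\in C^2(0,\infty),\qquad\eta''\text{ positive and strictly monotone}.
\end{equation}
Examples are $\eta(s)=s\log s$ and $\eta(s)=s^p$ with $1<p<\infty$, $p\neq2$. A weak solution is \textbf{admissible} if it takes values in a compact subset of $(0,\infty)$ and
\begin{equation}\label{adm}
\int\eta(\theta(t))\dif x\leq H_0:=\int\eta(\theta_0)\dif x,\qquad\forall t\geq0.
\end{equation}
This condition plays the role of Leray's energy inequality. It forces the datum to be attained strongly and it implies weak-strong uniqueness (Prop.~\ref{prop:ws}).

\medskip
\textbf{The main results}.
For odd symbols the nonlinearity is weakly continuous, and admissible solutions exist by compactness \cite{Re,IV}. For the other symbols this argument fails. C\'ordoba, Faraco and Gancedo \cite{CFG} recorded the existence of weak solutions of IPM for general data as an open problem (see also \cite{DF}). Weak solutions were later found for smooth data \cite{IV}, but they are not admissible. Since smooth solutions of IPM can blow up \cite{Zh}, the existence of global admissible solutions is a problem even for smooth data. We solve it for all bounded data.

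\begin{thm}\label{thm:main}
Assume \eqref{ND} and \eqref{C}. For every measurable $\theta_0$ satisfying \eqref{datum} there is a global admissible weak solution of \eqref{AS} with
$$
\int\eta(\theta(t))\dif x=\int\eta(\theta_0)\dif x\quad\text{for a.e. }t>0,
$$
and $a/4\leq\theta\leq M$, where $M$ depends only on $a$, $b$ and $m$.

Moreover, there is $t_*\in[0,\infty]$ such that this solution is renormalized on $[0,t_*)$ and, if $t_*<\infty$, infinitely many solutions with the same properties agree with it up to $t_*$.
\end{thm}

Here renormalized means that, for every continuous $f$, the function $f(\theta)$ solves the transport equation with velocity $T\theta$ and datum $f(\theta_0)$. In the plane no condition on the symbol is needed.

\begin{thm}\label{thm:2D}
Let $d=2$, let $m$ be any symbol as above and assume \eqref{C}. Every measurable $\theta_0$ satisfying \eqref{datum} has a global admissible weak solution. All admissible solutions agree with the Lipschitz solution starting from $\theta_0$ for as long as one exists.
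\end{thm}

\begin{rem}
The solution depends on the chosen $\eta$. After $t_*$ we do not claim that it is renormalized or that it stays in $[a,b]$. The quadratic Casimir is excluded by \eqref{C}, and we do not know whether Theorem~\ref{thm:main} holds for it. The choice $\eta(s)=s^2+\varepsilon s\log s$ gives solutions which obey weak-strong uniqueness and satisfy $\|\theta(t)\|_2^2\leq\|\theta_0\|_2^2+C(\theta_0)\,\varepsilon$.
\end{rem}

\subsection{The role of the Casimir in the relaxation}
Let $\K$ be the convex hull of the values of $\re m$ and let $\U$ be its interior. For planar IPM, $\K$ is the disc with diameter $\{0\}\times[-1,0]$. A weak limit of approximate solutions satisfies the relaxed equation
\begin{equation}\label{RAS}\tag{R}
\partial_t\theta+\dv(\theta\,T\theta+R)=0,\qquad\theta|_{t=0}=\theta_0,
\end{equation}
with $R\in V\K$, where $V$ is the variance of the Young measure. The defect $R$ may lie on the boundary of $V\K$, and the Young measure may use up the whole Casimir $H_0$. There seems to be no room for convex integration.

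However, the constraint on $R$ only sees two moments of the Young measure. Under \eqref{C}, a suitable two-point measure has the same two moments and a strictly smaller Casimir. Hence any oscillation releases some Casimir. The oscillations may disappear again, so the gain may be temporary. We make it permanent by means of the scaling symmetry of \eqref{AS}.

The main difficulty is that the limit is only measurable. Mollification produces an error which is small in $L^1$ but not in $L^\infty$, and which has no sign. On the other hand, $\K$ may lie in a half-space: for IPM, oscillations can only move mass downwards. A constant flux large enough to absorb this error would cost far more Casimir than we have. We mollify instead inside a family of oblique space-time cells, so that the large errors are confined to thin layers along their faces. Each face is tangent to a vector of $\U$, and so these errors can be absorbed by a divergence-free stream running along the face. This stream occupies a small volume \emph{at every time}.

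\medskip
\textbf{Organization of the paper}.
Section~\ref{sec:HP} reviews earlier work, states an h-principle and an existence theorem for subsolutions, and derives Theorems~\ref{thm:main}--\ref{thm:2D} from them. Section~\ref{sec:HPproof} contains the proof of the h-principle. The subsolution is constructed in Section~\ref{sec:rel}. Weak-strong uniqueness is checked in Appendix~\ref{sec:ws}.

\section{H-principle for \texorpdfstring{\eqref{AS}}{(AS)}}\label{sec:HP}

We use convex integration in the form developed by De Lellis and Sz\'ekelyhidi for the Euler equations \cite{DS1,DS2}. It reduces the construction of solutions to that of a solution of \eqref{RAS} satisfying certain strict inequalities.

\medskip
\textbf{Brief overview of earlier work}.
The method was adapted to IPM in \cite{CFG} and to a class of even symbols by Shvydkoy \cite{Sh}, in both cases to produce non-zero solutions with zero datum. Sz\'ekelyhidi \cite{Sz} computed the relaxation of the two-phase IPM equation, which in our notation is $R\in(1-\theta^2)\K$. Mengual \cite{Me} did the same for two fluids with different viscosities. The relaxation has been used to construct mixing solutions starting from flat or regular interfaces \cite{Sz,Me,CCF,FS}. These conserve all the Casimirs because they take only two values.

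Isett and Vicol \cite{IV} treated all the symbols satisfying \eqref{ND} and obtained global H\"older continuous solutions for every smooth datum. Their solutions become constant while the classical solution still exists, so weak-strong uniqueness fails for them.

For the Euler equations, solutions with no energy inequality were constructed for all $L^2$ data in \cite{Wi}, and admissible ones for a dense set of data in \cite{SW}. The existence of admissible solutions for all $L^2$ data was obtained only very recently \cite{Eu}. The subsolutions of the Euler equations form a convex set. This structure is not available for \eqref{AS}: the mean of two solutions has the defect $\frac14(\theta_1-\theta_2)T(\theta_1-\theta_2)$, which need not lie in any multiple of $\K$.

\medskip
\textbf{Subsolutions with a Casimir constraint}.
For every $y\neq0$ we have
\begin{equation}\label{support}
\max_{e\in\K}y\cdot e\geq y\cdot\re m(y)=0 .
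\end{equation}
Hence $0\in\K$, and \eqref{ND} gives $\U\neq\emptyset$. We shall use without comment that $V\K+V'\U\subset(V+V')\U$ for $V\geq0$, $V'>0$. In particular, $V\U$ increases with $V>0$. For $\alpha<\beta$ we write
$$
\Var(\alpha,\beta;\theta):=(\theta-\alpha)(\beta-\theta),\qquad
L(\alpha,\beta;\theta):=\eta(\alpha)+\frac{\eta(\beta)-\eta(\alpha)}{\beta-\alpha}(\theta-\alpha).
$$
For $\theta\in[\alpha,\beta]$ these are the variance and the $\eta$-moment of the probability measure on $\{\alpha,\beta\}$ with mean $\theta$. Since $\eta\in C^2$, the function $L$ is Lipschitz when its arguments stay in a compact subset of $(0,\infty)$.

We call a function \textbf{a.e.\ continuous} if its restriction to the complement of some null set is continuous. If $f(t,x)$ is bounded and a.e.\ continuous, then so is $t\mapsto\int f(t,x)\dif x$, by Fubini's theorem and dominated convergence.

\begin{defi}\label{def:sub}
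Let $0\leq t_*<\infty$ and $0<\alpha_-<a\leq b<\beta_+$. A \textbf{strict subsolution} consists of a bounded weak solution $(\theta,R)$ of \eqref{RAS} on $\R_+\times\T^d$, with $R=0$ and $a\leq\theta\leq b$ for $t<t_*$, and two functions $\alpha,\beta$ defined for $t>t_*$, such that:
\begin{enumerate}[(S1)]
\item For $t>t_*$ the functions $\theta,T\theta,R,\alpha,\beta$ are a.e.\ continuous and $\alpha_-\leq\alpha<\theta<\beta\leq\beta_+$.
\item For every compact interval $I\subset(t_*,\infty)$ there is $\mu>0$ with
$$
B_\mu(R)\subset\Var(\alpha,\beta;\theta)\,\U\ \text{ a.e. in }I\times\T^d,\qquad
\int L(\alpha,\beta;\theta)\dif x\leq H_0-\mu\ \text{ a.e. in }I.
$$
\end{enumerate}
\end{defi}

\begin{thm}[H-principle]\label{thm:HP}
Given a strict subsolution, there are infinitely many weak solutions $\theta$ of \eqref{AS}, with values in $[\alpha_-,\beta_+]$, which agree with it for $t<t_*$ and satisfy $\int\eta(\theta(t))\dif x=H_0$ for a.e.\ $t>t_*$.
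\end{thm}

\begin{thm}\label{thm:sub}
Assume \eqref{ND}, \eqref{C} and \eqref{datum}. There are $t_*\in[0,\infty]$ and a renormalized solution on $[0,t_*)$ with values in $[a,b]$. If $t_*<\infty$, it extends to a strict subsolution with $\alpha_-=a/4$ and $\beta_+=M(a,b,m)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Renormalized solutions conserve every Casimir for a.e.\ $t$. Thus Theorem~\ref{thm:sub}, followed by Theorem~\ref{thm:HP} if $t_*<\infty$, gives solutions with equality in \eqref{adm} for a.e.\ $t$. The inequality at the remaining times follows from weak continuity in time and the convexity of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2D}]
If $m$ is not odd, apply Theorem~\ref{thm:main}. If $m$ is odd, then $\K=\{0\}$. The limit in Lemma~\ref{lem:limit} below is then a weak solution, and it is admissible by Jensen's inequality; this is Resnick's theorem. The last assertion is Proposition~\ref{prop:ws}.
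\end{proof}

\section{Proof of the h-principle}\label{sec:HPproof}

As for the two-phase problem (cf.~\cite{Sz} and \cite[\S4.1]{Me}), we first find admissible segments whose length is proportional to the variance.

\begin{lemma}\label{lem:seg}
Let $\alpha_-\leq\alpha<\theta<\beta\leq\beta_+$, $V=\Var(\alpha,\beta;\theta)$ and $e\in\U$. There is a unit vector $\xi$ such that, for all $|w|\leq A:=V/(4d(\beta_+-\alpha_-))$, the number $V_w:=\Var(\alpha,\beta;\theta+w)$ is at least $V/2$ and
\begin{equation}\label{seg}
Ve+(\alpha+\beta-2\theta)we-w^2\re m(\xi)\in V_w\,\U .
\end{equation}
\end{lemma}

\begin{proof}
By Carath\'eodory's theorem, $e$ is a convex combination of $d+1$ values of $\re m$. Let $\re m(\xi)$ be one with weight at least $1/(d+1)$. Then $e_s:=e+s(e-\re m(\xi))$ lies in $\K$ for $s=1/d$, and therefore in $\U$ for $0\leq s<1/d$.

We have $V_w=V+(\alpha+\beta-2\theta)w-w^2$, with $|(\alpha+\beta-2\theta)w|\leq V/8$ and $w^2\leq V/(64d^2)$. Hence $V_w\geq V/2$ and $s:=w^2/V_w<1/d$. The left-hand side of \eqref{seg} equals $V_we_s$.
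\end{proof}

In this section $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and the scalar product of $L^2(e^{-t}\dif t\dif x)$. Throughout, $\Delta^{-1}$ acts on the mean-free part of its argument.

\begin{lemma}\label{lem:pert}
Let $(\theta,R,\alpha,\beta)$ be a strict subsolution and $I\subset(t_*,\infty)$ a compact interval. For all large $\lambda$ there are strict subsolutions $(\theta+w_\lambda,R_\lambda,\alpha,\beta)$, equal to the given one for $t\notin I$, such that $w_\lambda\rightharpoonup0$ and
$$
\liminf_{\lambda\to\infty}\|w_\lambda\|\geq c\,\|\mathbf 1_I\Var(\alpha,\beta;\theta)\|,\qquad c=c(d,\alpha_-,\beta_+)>0.
$$
\end{lemma}

\begin{proof}
Write $u=T\theta$ and $V=\Var(\alpha,\beta;\theta)$. We discard a null set outside which all the functions in (S1) are continuous and the inclusion in (S2) holds on $I\times\T^d$.

\textit{Step 1. One wave}. Let $z_\circ$ be an interior point of $I\times\T^d$. A subscript $\circ$ denotes evaluation at $z_\circ$. Apply Lemma~\ref{lem:seg} at $z_\circ$ with $e=R_\circ/V_\circ$, and put
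$$
v=u_\circ+(\alpha_\circ+\beta_\circ-2\theta_\circ)e,\qquad\vartheta=\lambda\,\xi\cdot(x-tv).
$$
Let $B\subset I\times\T^d$ be a small ball centered at $z_\circ$. Let $\phi\in C_c^\infty(B;[0,\frac12])$ be the rescaling to $B$ of a fixed non-zero bump, and define
$$
w=\lambda^{-1}\xi\cdot\nabla(A\phi\sin\vartheta)=A\phi\cos\vartheta+O(\lambda^{-1}).
$$
If $g\in C_c^\infty(B)$ and $k\in\Z\setminus\{0\}$, the spatial Fourier coefficients of $ge^{ik\vartheta}$ decay rapidly away from $k\lambda\xi/2\pi$. Hence, uniformly in $(t,x)$,
\begin{equation}\label{micro}
T(ge^{ik\vartheta})=m(k\xi)ge^{ik\vartheta}+O(\lambda^{-1}),\qquad\nabla\Delta^{-1}(ge^{ik\vartheta})=O(\lambda^{-1}).
\end{equation}
This is the simplest case of the microlocal lemma of \cite{IV}. It gives
$$
wTw=w^2\re m(\xi)-P+O(\lambda^{-1}),\qquad P:=A^2\phi^2\sin\vartheta\cos\vartheta\,\im m(\xi).
$$
Let $f=(\partial_t+v\cdot\nabla)w-\dv P$, which has zero mean in $x$. We have $(\partial_t+v\cdot\nabla)\vartheta=0$ and, as in \cite{IV}, $\im m(\xi)\cdot\nabla\vartheta=0$. Thus no positive power of $\lambda$ appears in $f$, and \eqref{micro} gives $\nabla\Delta^{-1}f=O(\lambda^{-1})$. We set
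\begin{align*}
R'&=(v-u_\circ)w-w^2\re m(\xi)-E,\\
E&=w(u-u_\circ)+(\theta-\theta_\circ)Tw+\big(wTw-w^2\re m(\xi)+P\big)+\nabla\Delta^{-1}f .
\end{align*}
Then
$$
(\theta+w)(u+Tw)+R'-\theta u=vw+\theta_\circ Tw-P-\nabla\Delta^{-1}f,
$$
and the divergence of this field is $-\partial_tw$. So $(\theta+w,R+R')$ solves \eqref{RAS}.

The field $R'$ vanishes for $t\notin I$ and is $O(\lambda^{-1})$ outside $B$. In $B$ we have $|E|\leq C\operatorname{osc}_B(\theta,u)+O(\lambda^{-1})$, and $|w|\leq A$ for large $\lambda$. By compactness, \eqref{seg} holds with a positive margin which depends only on $z_\circ$. Therefore, if $B$ is small and then $\lambda$ is large, (S1) and the inclusion in (S2) hold in $B$ with a margin independent of $\lambda$.

Finally, $L$ is affine in $\theta$ and $\int w\dif x=0$. So at time $t$ the integral $\int L\dif x$ changes by at most $C\operatorname{osc}_B(\alpha,\beta)\,|B_t|$, where $B_t$ is the time slice of $B$. We take $B$ so small that this is at most $\frac\mu2|B_t|$, with $\mu$ as in (S2).

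\textit{Step 2. Covering}. By Vitali's theorem there are finitely many disjoint balls $B_i$ as above, with centers $z_i$, such that $\sum_iV(z_i)^2\|\mathbf 1_{B_i}\|^2\geq\frac12\|\mathbf 1_IV\|^2$. Put
$$
w_\lambda=\sum_iw_i,\qquad R_\lambda=R+\sum_iR_i'-\sum_{i\neq j}w_iTw_j .
$$
The last sum is $O(\lambda^{-1})$ by \eqref{micro}, so this is a strict subsolution for large $\lambda$. Moreover $w_\lambda\rightharpoonup0$ and $\|w_\lambda\|^2\to\frac12\sum_iA_i^2\|\phi_i\|^2$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HP}]
Let $I_n=[t_*+\frac1n,t_*+n]$. Starting at $n=2$ from the given subsolution, we define strict subsolutions $(\theta_n,R_n,\alpha_n,\beta_n)$ inductively. The gap
$$
g_n(t)=H_0-\int L(\alpha_n,\beta_n;\theta_n)\dif x,\qquad t>t_*,
$$
is positive, uniformly bounded and a.e.\ continuous. First we widen the interval:
$$
\alpha_{n+1}=\alpha_n-c_0g_n(\alpha_n-\alpha_-),\qquad\beta_{n+1}=\beta_n+c_0g_n(\beta_+-\beta_n).
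$$
Since $L$ is Lipschitz, we can fix $c_0>0$ so that $c_0g_n<1$ and the new gap is at least $g_n/2$. The variance increases, so we still have a strict subsolution. Next we apply Lemma~\ref{lem:pert} on $I_n$ to get $\theta_{n+1}=\theta_n+w_n$ with
\begin{equation}\label{choice}
\|w_n\|\geq\tfrac c2\|\mathbf 1_{I_n}\Var(\alpha_n,\beta_n;\theta_n)\|,\qquad|(w_n,\theta_k)|\leq2^{-n}\quad(2\leq k\leq n).
\end{equation}
The norms $\|\theta_n\|$ are bounded and $\|\theta_{n+1}\|^2\geq\|\theta_n\|^2-2^{1-n}$, so they converge. For $n>k$,
$$
\|\theta_n-\theta_k\|^2\leq\|\theta_n\|^2-\|\theta_k\|^2+2^{2-k}.
$$
Hence $\theta_n$ converges strongly to some $\theta$. Also $\alpha_n\downarrow\alpha_\infty$ and $\beta_n\uparrow\beta_\infty$. By \eqref{choice}, $\Var(\alpha_n,\beta_n;\theta_n)\to0$ in $L^2_{\rm loc}$. As $\U$ is bounded, $R_n\to0$, and $\theta$ is a weak solution. Moreover $\theta\in\{\alpha_\infty,\beta_\infty\}$ a.e.\ for $t>t_*$, so that $\eta(\theta)=L(\alpha_\infty,\beta_\infty;\theta)$.

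Along a subsequence, $g_n(t)\to g(t):=H_0-\int\eta(\theta(t))\dif x\geq0$ for a.e.\ $t>t_*$. Suppose that $g(t)>0$. Then $\sum_ng_n(t)=\infty$, which forces $\alpha_\infty(t)=\alpha_-$ and $\beta_\infty(t)=\beta_+$. By conservation of mass and convexity,
$$
\int\eta(\theta(t))\dif x=\int L(\alpha_-,\beta_+;\theta(t))\dif x=\int L(\alpha_-,\beta_+;\theta_0)\dif x\geq H_0,
$$
a contradiction. Hence $g=0$ a.e.

In \eqref{choice} we may also require $|(w_n,\phi)|\leq\varepsilon2^{-n}$ for any $\varepsilon>0$ and finitely many given $\phi$. So the initial subsolution lies in the weak closure of the set of solutions thus constructed. It is not one of them, because its Casimir is smaller than $H_0$ for a.e.\ $t>t_*$. This set is therefore infinite.
\end{proof}

\section{The relaxation}\label{sec:rel}

Here we prove Theorem~\ref{thm:sub}. The first lemma does not use \eqref{ND}. The inclusion in it is the usual bound given by the H-measures of Tartar and G\'erard \cite{Ta,Ge}.

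\begin{lemma}\label{lem:limit}
There are a weak solution $(\theta,R)$ of \eqref{RAS} and a Young measure $\nu_{t,x}$ on $[a,b]$ with mean $\theta$ such that $V:=\int(s-\theta)^2\dif\nu(s)$ and $H:=\int\eta\dif\nu$ satisfy
\begin{equation}\label{limit}
R\in V\K\ \text{ a.e.},\qquad\int H\dif x=H_0\ \text{ for a.e. }t,\qquad\partial_tH+\dv\Gamma=0
\end{equation}
for some $\Gamma\in L^\infty_tL^2_x$. If $V=0$ a.e.\ for $t<t_1$, then $\theta$ is a renormalized solution on $[0,t_1)$.
\end{lemma}

\begin{proof}
The operator $T_k=Te^{\Delta/k}$ has a smooth divergence-free kernel $N_k$. By Picard's theorem, the equation
$$
\partial_tX(t,x)=\int N_k(X(t,x)-X(t,y))\,\theta_0(y)\dif y,\qquad X(0,x)=x,
$$
defines a global measure-preserving flow. Let $\theta_k(t)=\theta_0\circ X(t)^{-1}$. For every continuous $f$,
\begin{equation}\label{approx}
\partial_tf(\theta_k)+\dv(f(\theta_k)T_k\theta_k)=0.
\end{equation}
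The velocities are bounded in $L^\infty_tL^2_x$. Along a subsequence, $\theta_k\to\theta$ in $C_{\rm loc}([0,\infty);H^{-1})$ and $(\theta_k)$ generates a Young measure $\nu$. Put $w_k=\theta_k-\theta$. We may assume that $w_kT_kw_k\rightharpoonup R$ and $\eta(\theta_k)T_k\theta_k\rightharpoonup\Gamma$ in $L^2_{\rm loc}$. Since $T_k\theta\to T\theta$ strongly and $T_kw_k\rightharpoonup0$, we obtain \eqref{RAS} and the last two statements in \eqref{limit}.

The symbols of $T_k$ satisfy $|m_k(n)-m_k(n')|\leq C|n-n'|/(1+|n'|)$ on $\Z^d$, uniformly in $k$. Hence, for smooth $\phi(t,x)$ with compact support in time, the commutators $[T_k,\phi]$ are uniformly bounded from $H^{-1}$ to $L^2$. By Plancherel's identity and \eqref{support}, for every $y\in\R^d$,
$$
\iint\phi^2\,y\cdot R=\lim_k\iint\phi w_k\;y\cdot T_k(\phi w_k)\leq\Big(\max_{e\in\K}y\cdot e\Big)\iint\phi^2V.
$$
Thus $R\in V\K$ a.e. If $V=0$ for $t<t_1$, then $\theta_k\to\theta$ strongly there, and \eqref{approx} passes to the limit.
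\end{proof}

We keep this notation for the rest of the section, and write $u=T\theta$, $F=\theta u+R$ and $z=(t,x)$.

\subsection{Smoothing in one cell}
By \eqref{ND}, the open set $\U$ contains two linearly independent rational vectors. Their orthogonal hyperplanes are generated by integer vectors and together span $\R^d$. So there are a basis $n_1,\dots,n_d\in\Z^d$ of $\R^d$, vectors $e_1,\dots,e_d\in\U$ (not necessarily distinct) and $\kappa>0$ with
\begin{equation}\label{dirs}
e_i\cdot n_i=0,\qquad\overline{B_\kappa(e_i)}\subset\U .
\end{equation}
Put $n_0=n_1$, $e_0=e_1$ and
$$
\ell_0(z)=t+n_0\cdot x,\qquad\ell_i(z)=n_i\cdot x\quad(1\leq i\leq d).
$$
For small $r=2^{-k}$, a \textbf{cell} of size $r$ is a connected component of $\{z\in\R\times\T^d:\ell_i(z)\notin r\Z\ \ \forall i\}$. It is an open parallelepiped. Its $\delta$-\textbf{core} is the subset where $\dist(\ell_i/r,\Z)\geq\delta$ for all $i$, and the rest is its $\delta$-\textbf{layer}. We denote by $Q_t$ the slice of a cell $Q$ at time $t$.

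The next lemma smooths the space-time current $(\theta,F)$ inside one cell, in the manner of de Rham's regularization \cite{dR}. The essential point is that the constant $K$ does not depend on $z_0$ or $\delta$, although $u$ may be unbounded.

\begin{lemma}\label{lem:cell}
There is $K=K(a,b,m)$ with the following property. For a.e.\ $z_0=(t_0,x_0)$, every $\delta>0$ and all sufficiently small $r$, let $Q$ be the cell of size $r$ containing $z_0$. Then there is $(\theta',F')\in L^\infty\times L^2$, vanishing outside $Q$ and solving $\partial_t\theta'+\dv F'=0$, such that
$$
\theta^Q:=\theta+\theta',\qquad R^Q:=F+F'-\theta^Q\,T\theta^Q
$$
satisfy:
\begin{enumerate}[(a)]
\item In $Q$, the functions $\theta^Q,T\theta^Q,R^Q$ are continuous, $a-\delta\leq\theta^Q\leq b+\delta$ and $|R^Q|\leq K$.
\item In the $\delta$-core, $|\theta^Q-\theta(z_0)|+|R^Q-R(z_0)|\leq\delta$.
\item Outside $\overline Q$, the field $T\theta'$ is continuous and $|T\theta'|\leq\delta(1+|x-x_0|/r)^{-d-1}\mathbf 1_{\{Q_t\neq\emptyset\}}$.
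\item For a.e.\ $t$, $\big|\int_{Q_t}(H-H(z_0))\dif x\big|\leq\delta r^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following standard facts (see e.g.~\cite{St}). The operator $T$ is bounded on $L^p$ for $1<p<\infty$ and from $L^\infty$ to BMO. It is a multiple of the identity plus a singular integral whose kernel has gradient $O(|x|^{-d-1})$.

Let $p=4(d+2)$. Take a Lebesgue point $z_0$ of $\theta$, $u$, $R$, $F$, $H$, $|\Gamma|^2$ and $|u|^p$, with $t_0>0$, which lies on no face of any cell. We change variables by $z\mapsto(z-z_0)/r$. Then $Q$ has size one and contains the origin, the period becomes $1/r$, and the symbol is unchanged. From now on $|t|$ is bounded by a fixed constant and $|x|$ is the distance to the origin in the new torus. The symbol $\lesssim$ allows constants which depend on $z_0$, but not on $r$, $\delta$ or the indices $j,N$ below.

\textit{Step 1. Two preliminary estimates}. The averages of $|u|^p$ over all space-time balls centered at $z_0$ are bounded, if $u$ is extended by zero to negative times. Hence the $L^p$ norm of $u$ on a ball of fixed radius around $(t,x)$ is $\lesssim(1+|x|)^{1/4}$. By H\"older's inequality, on a box around $(t,x)$ with sides comparable to $4^{-j}$ in time and $2^{-j}$ in space,
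\begin{equation}\label{box}
\text{the average of }|\theta|+|u|+|F|\ \text{ is }\ \lesssim2^{j/4}(1+|x|)^{1/4}.
\end{equation}
Next, let $G$ be a smooth periodic field and $x$ a point such that $|G(x)|+|\nabla G(x)|\leq\Lambda$ and $|G(y)-G(x)-\nabla G(x)(y-x)|\leq\Lambda|y-x|^{3/2}$ for $|y-x|\leq1$. Then
\begin{equation}\label{kernel}
|T\dv G(x)|\leq C\Lambda+C\int_{|y-x|>1}\frac{|G(y)|}{|x-y|^{d+1}}\dif y,
\end{equation}
with $C$ independent of the period. To see this, subtract from $G$ its first-order Taylor polynomial at $x$ multiplied by a fixed cutoff. That piece contributes at most $C\Lambda$. The remainder is absolutely integrable against the gradient of the kernel.

\textit{Step 2. The corrected current}. Let $\psi(t)$ and $\varphi(x)$ be smooth probability densities supported in the unit balls. Put $\varphi_j(x)=2^{jd}\varphi(2^jx)$, and let $P_j$ be the convolution with $4^j\psi(4^jt)\varphi_j(x)$. We write $\Dv$ for the space-time divergence, with index $0$ for time. The kernel of $P_1-P_0$ has integral zero, so it equals $\Dv k$ for a smooth compactly supported field $k=(k^0,k')$. By scaling, the kernel of $P_{j+1}-P_j$ is $\Dv k_j$, where
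$$
k_j(t,x)=2^{j(d+2)}\,(4^{-j}k^0,\,2^{-j}k')(4^jt,2^jx).
$$
Let $J=(\theta,F)$, so that $\Dv J=0$. The smooth antisymmetric matrices
$$
A_j^{\mu\nu}=k_j^\nu*J^\mu-k_j^\mu*J^\nu,\qquad0\leq\mu,\nu\leq d,
$$
satisfy $\Dv A_j=(P_{j+1}-P_j)J$, the divergence being taken in $\nu$. Their first row is $(0,W_j)$, with $W_j=k_j'*\theta-k_j^0*F$. By \eqref{box} and the boundedness of $\theta$,
\begin{equation}\label{AW}
|A_j|\lesssim2^{-3j/4}(1+|x|)^{1/4},\qquad2^j|W_j|+|\nabla_xW_j|\lesssim(1+|x|)^{1/4}.
\end{equation}

Fix a large integer $N\geq1/\delta$. For $j\geq N$ choose $\chi_j\in C_c^\infty(Q;[0,1])$ equal to $1$ on the $\frac1j$-core and supported in the $\frac1{j+1}$-core, with $\|\chi_j\|_{C^2}\lesssim j^4$. Set $\chi_{N-1}=0$ and
$$
\av f:=\sum_{j\geq N}(\chi_j-\chi_{j-1})P_jf .
$$
This sum is locally finite in $Q$. If $j=j(z)$ is the first index with $\chi_j(z)>0$, then at $z$ we have $\av f=\chi_jP_jf+(1-\chi_j)P_{j+1}f$. Summation by parts gives
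\begin{equation}\label{abel}
\sum_{j\geq N}\chi_j(P_{j+1}-P_j)f=\mathbf 1_Qf-\av f .
\end{equation}
For $f\in L^2_{\rm loc}$ the series converges in $L^2$, since its partial sums are dominated by a multiple of the parabolic maximal function of $f$. We define
$$
J'=(\theta',F'):=-\sum_{j\geq N}\Dv(\chi_jA_j).
$$
It vanishes outside $Q$, and $\Dv J'=0$ by antisymmetry. By \eqref{abel},
\begin{equation}\label{newJ}
J+J'=\av J-E\quad\text{in }Q,\qquad E:=\sum_{j\geq N}A_j\nabla_{t,x}\chi_j .
\end{equation}
The field $E$ is smooth in $Q$. At $z$ only the term $j=j(z)$ can be non-zero, so $|E(z)|\lesssim j^42^{-3j/4}$.

\textit{Step 3. The corrected velocity}. We have $\theta'=-\sum_j\dv(\chi_jW_j)$ and $T\dv W_j=(P_{j+1}-P_j)u$. Hence, by \eqref{abel},
\begin{equation}\label{newu}
T\theta'=\av u-\mathbf 1_Qu-E',\qquad E':=\sum_{j\geq N}\big(T\dv(\chi_jW_j)-\chi_jT\dv W_j\big).
\end{equation}
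The $j$-th term of $E'$ is continuous. At $(t,x)$ it equals $T\dv G(x)$ with $G=(\chi_j(t,\cdot)-\chi_j(t,x))W_j(t,\cdot)$. If $x$ is within distance one of $Q_t$, then \eqref{AW} and interpolation show that \eqref{kernel} applies with $\Lambda\lesssim j^42^{-j/2}$, and the integral there is $\lesssim2^{-j}$. Otherwise $\Lambda=0$ and $G$ is supported in $Q_t$. Summing in $j$, we find that $E'$ is continuous, vanishes when $Q_t=\emptyset$, and satisfies
$$
|E'|\lesssim2^{-N/4}(1+|x|)^{-d-1}.
$$
This proves (c) for large $N$, and also the continuity statement in (a).

\textit{Step 4. The defect}. By \eqref{box}, $|\av u(z)|\lesssim2^{j(z)/4}$ in $Q$. Thus \eqref{newJ} and \eqref{newu} give
\begin{equation}\label{newR}
|\theta^Q-\av\theta|+\big|R^Q-\av R-(\av{\theta u}-\av\theta\av u)\big|\lesssim2^{-N/4}\quad\text{in }Q.
\end{equation}
To bound the covariance, fix $z=(t,x)\in Q$ and put $j=j(z)$ and $U(s)=(u(s)*\varphi_j)(x)$. By the BMO bound, the mean of $|u(s)-U(s)|$ over $B_{2^{-j}}(x)$ is at most $C(m)b$ for every $s$. For $|s-t|\leq4^{-j}$ the equation gives
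$$
U(s)-U(t)=-T\dv G(x),\qquad G=\int_t^sF(s')*\varphi_j\dif s'.
$$
By \eqref{box}, $|\nabla^iG(y)|\lesssim2^{(i-7/4)j}(1+|y|)^{1/4}$ for $i=0,1,2$. Then \eqref{kernel} yields $|U(s)-U(t)|\lesssim2^{-j/4}$, which is at most $b$ for large $N$. The functional $f\mapsto\av f(z)$ is a probability measure, bounded by a fixed multiple of the normalized Lebesgue measure on $(t-4^{-j},t+4^{-j})\times B_{2^{-j}}(x)$. Therefore, at $z$,
$$
|\av{\theta u}-\av\theta\av u|\leq b\,\av{|u-U(t)|}\leq C(m)b^2.
$$
Also $|R|\leq C(m)b^2$ by \eqref{limit}, and $a\leq\av\theta\leq b$. So (a) follows from \eqref{newR} for large $N$.

We now fix $N$, depending on $z_0$ and $\delta$, so that all the above holds and the left-hand side of \eqref{newR} is at most $\delta/2$. In the $\delta$-core we have $\av f=P_Nf$. For $f=\theta,u,\theta u,R$, this converges uniformly to $f(z_0)$ as $r\to0$. This proves (b).

\textit{Step 5. The time slices}. As $r\to0$, the rescaled $H$ is bounded and converges to $H(z_0)$ in $L^1_{\rm loc}$, while the rescaled $\Gamma$ is bounded in $L^2_{\rm loc}$. Let $\phi\in C_c^1(\R^d)$. By \eqref{limit}, the functions $t\mapsto\int(H-H(z_0))\phi\dif x$ are bounded in $H^1_{\rm loc}$. They tend to zero in $L^1_{\rm loc}$, and therefore in $L^\infty_{\rm loc}$. The slices $Q_t$ are convex subsets of a fixed ball, so their indicator functions form a precompact subset of $L^1(\R^d)$. This proves (d).
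\end{proof}

\subsection{Two-point measures}
Put
$$
V_{\max}=b^2+(d+1)\frac K\kappa+2,\qquad M=2b+\frac{4V_{\max}}a,\qquad
s_\sharp=\begin{cases}M&\text{if $\eta''$ decreases},\\ a/4&\text{if $\eta''$ increases}.\end{cases}
$$
For $(s,v)\in[a/2,2b]\times[0,V_{\max}]$, the point $s^*=s+v/(s-s_\sharp)$ lies in $[a/4,M]$. There is a probability measure on $\{s_\sharp,s^*\}$ with mean $s$, and its variance is $v$. We denote its $\eta$-moment by $\Phi(s,v)$. The function $\Phi$ is Lipschitz.

The following lemma is an instance of the Chebyshev--Markov theory of moments \cite{KS}. It is the only place where the monotonicity of $\eta''$ is used.

\begin{lemma}\label{lem:moment}
If a probability measure $\nu$ on $[a,b]$ has mean $s$ and variance $v$, then $\Phi(s,v)\leq\int\eta\dif\nu$. Equality implies $v=0$.
\end{lemma}

\begin{proof}
Write $\eta(y)=\eta(s^*)+\eta'(s^*)(y-s^*)+D(y)(y-s^*)^2$, where
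$$
D(y)=\int_0^1(1-\tau)\,\eta''(s^*+\tau(y-s^*))\dif\tau .
$$
Let $q$ be the quadratic polynomial obtained by replacing $D(y)$ with $D(s_\sharp)$. It agrees with $\eta$ at $s^*$ and $s_\sharp$. As the two measures have the same first two moments, $\Phi(s,v)=\int q\dif\nu$. The function $D$ is strictly monotone in the same sense as $\eta''$, so $D>D(s_\sharp)$ on $[a,b]$. Hence $\eta>q$ on $[a,b]\setminus\{s^*\}$.
\end{proof}

We define the \textbf{released Casimir} and the first time at which it appears:
\begin{equation}\label{tstar}
h(t):=H_0-\int\Phi(\theta,V)\dif x\geq0,\qquad t_*:=\sup\{t\geq0:\ h=0\text{ a.e. in }(0,t)\}.
\end{equation}
By Lemmas~\ref{lem:limit} and~\ref{lem:moment}, $V=0$ and $R=0$ for $t<t_*$, and $\theta$ is a renormalized solution on $[0,t_*)$. This proves Theorem~\ref{thm:sub} if $t_*=\infty$. From now on $t_*<\infty$.

\subsection{Smoothing almost everywhere}

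\begin{prop}\label{prop:smooth}
There are $\delta_0,C>0$, depending only on $a,b,m,\eta$, with the following property. Let $\delta:(t_*,\infty)\to(0,\delta_0]$ be continuous and non-decreasing. Then there are a bounded weak solution $(\tilde\theta,\tilde R)$ of \eqref{RAS}, equal to $(\theta,0)$ for $t<t_*$, and a function $\tilde V$ such that, for $t>t_*$:
\begin{enumerate}[(i)]
\item $\tilde\theta,T\tilde\theta,\tilde R,\tilde V$ are a.e.\ continuous, $a/2\leq\tilde\theta\leq2b$ and $0<\tilde V\leq V_{\max}-1$.
\item $B_{\delta(t)}(\tilde R)\subset\tilde V\,\U$ a.e.
\item The function $\tilde h:=H_0-\int\Phi(\tilde\theta,\tilde V)\dif x$ satisfies
$$
\tilde h(t)\geq-C\delta(t)\ \text{ a.e.},\qquad\int_{t_*}^te^{-s}|\tilde h-h|\dif s\leq C\delta(t).
$$
\end{enumerate}
\end{prop}

\begin{proof}
Call a cell $Q$ $\epsilon$-\emph{good} if it contains a point $z_Q$ with the following three properties. The conclusions of Lemma~\ref{lem:cell} hold with $z_0=z_Q$ and tolerance $\epsilon$. The relations $\theta\in[a,b]$, $V\leq b^2$, $R\in V\K$ and $\Phi(\theta,V)\leq H$ hold at $z_Q$. Finally,
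\begin{equation}\label{PhiQ}
\int_Q|\Phi(\theta,V)-\Phi_Q|\leq\epsilon|Q|,\qquad\Phi_Q:=\Phi(\theta(z_Q),V(z_Q)).
\end{equation}
For a.e.\ $z$ and every $\epsilon>0$, all sufficiently small cells containing $z$ are $\epsilon$-good.

For $n\geq2$ let $I_n=(t_*+\frac1n,t_*+n)$ and $\varepsilon_n=2^{-n}n^{-1}\delta(t_*+\frac1n)$. As $\delta$ is non-decreasing,
\begin{equation}\label{sum}
\sum_{n:\,t_*+1/n\leq t}n\,\varepsilon_n\leq\delta(t).
\end{equation}

\textit{Step 1. Cells and streams}. We construct inductively finite families of cells, called generations, and smooth functions $f_i^n:\R\times\T^d\to[0,1]$ for $0\leq i\leq d$. We start from $f_i^1=0$.

Let $O_n$ be $I_n\times\T^d$ minus the closures of the cells of the previous generations. Choose $\zeta_n\in C_c^\infty(O_n;[0,1])$ equal to $1$ on an open set $O_n'$ with $|O_n\setminus O_n'|\leq1/n$. Let $\delta_n\leq\varepsilon_n$ and a dyadic $r_n$ be two parameters, fixed below. Take a smooth $1$-periodic function $g_n$ with values in $[0,1]$ and mean at most $3\delta_n$, equal to $1$ within distance $\delta_n$ of $\Z$. Define
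$$
f_i^n=f_i^{n-1}+(1-f_i^{n-1})\,\zeta_n\,g_n(\ell_i/r_n),\qquad
Z_n=\nabla\Delta^{-1}\dv\sum_{i=0}^d(f_i^n-f_i^{n-1})e_i .
$$
For every $t$, the map $x\mapsto\ell_i(t,x)/r_n$ sends the Lebesgue measure of $\T^d$ to that of $\R/\Z$, because $n_i/r_n$ is a non-zero integer vector. Hence
\begin{equation}\label{thin}
\int g_n(\ell_i/r_n)\dif x\leq3\delta_n\quad\text{for every }t.
\end{equation}
Since $e_i\cdot n_i=0$, no derivative falls on $g_n$:
$$
\dv\big((f_i^n-f_i^{n-1})e_i\big)=g_n(\ell_i/r_n)\;e_i\cdot\nabla\big((1-f_i^{n-1})\zeta_n\big).
$$
By \eqref{thin}, this tends to zero in $L^\infty_tL^{d+1}_x$ as $\delta_n\to0$, uniformly in $r_n$. We fix $\delta_n$ so small that $|Z_n|\leq\varepsilon_n$ for any $r_n$. Then we fix $r_n$ so small that the $\delta_n$-good cells of size $r_n$ contained in $O_n'$ cover $O_n'$ up to measure $1/n$. These cells form the $n$-th generation.

The cells of all the generations are disjoint and cover almost all of $\{t>t_*\}$. By the core and the layer of a cell of generation $n$ we mean its $\delta_n$-core and its $\delta_n$-layer. Let $f_i=\lim_nf_i^n$ and $Z=\sum_nZ_n$. In a cell of generation $n$ we have $f_i=f_i^n$, so $f_i$ is smooth there. At each point of its layer at least one $f_i$ equals $1$. The field $Z$ is continuous and, by \eqref{sum} and \eqref{thin},
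\begin{equation}\label{stream}
\dv\Big(\sum_if_ie_i-Z\Big)=0,\qquad|Z|\leq\delta(t),\qquad\int f_i\dif x\leq3\delta(t).
\end{equation}
In particular, at time $t$ the layers have total volume at most $3(d+1)\delta(t)$.

\textit{Step 2. Gluing}. Let $(\theta'_Q,F'_Q)$ be the correction of Lemma~\ref{lem:cell} in the cell $Q$, and set
$$
\tilde\theta=\theta+\sum_Q\theta'_Q,\qquad\tilde F=F+\sum_QF'_Q .
$$
The summands have disjoint supports. The first series is bounded, so it converges in $L^2_{\rm loc}$. In a cell $Q$ we therefore have
$$
\tilde\theta=\theta^Q,\qquad T\tilde\theta=T\theta^Q+Y_Q,\qquad\tilde F-\tilde\theta\,T\tilde\theta=R^Q-\theta^QY_Q,\qquad Y_Q:=\sum_{Q'\neq Q}T\theta'_{Q'}.
$$
Among the cells of generation $n$ which meet a given time slice, at most $C$ have their base point over any given spatial ball of radius $r_n$. By (c), that generation contributes at most $C\delta_n\mathbf 1_{I_n}(t)$ to $Y_Q$. Hence $Y_Q$ is continuous in $Q$ and $|Y_Q|\leq C\delta(t)$. It follows that $\tilde F\in L^\infty_tL^2_x$. So the second series also converges in $L^2$ on bounded time intervals, and $\partial_t\tilde\theta+\dv\tilde F=0$ with datum $\theta_0$.

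In each cell $Q$ we define
\begin{align*}
\tilde R&=\tilde F-\tilde\theta\,T\tilde\theta+\frac K\kappa\Big(\sum_if_ie_i-Z\Big)+C_1\delta(t)e_0,\\
\tilde V&=V(z_Q)+\frac K\kappa\sum_if_i+C_1\delta(t),
\end{align*}
where $C_1=C_1(a,b,m)$ is chosen below. By \eqref{stream}, $(\tilde\theta,\tilde R)$ solves \eqref{RAS}. Property (i) holds if $\delta_0\leq\min(a/2,1/C_1)$.

\textit{Step 3. The inclusion}. Let $R^\flat$ equal $R(z_Q)$ in the core of $Q$ and $R^Q$ in its layer. We claim that
$$
R^\flat+\frac K\kappa\sum_if_ie_i\in\Big(V(z_Q)+\frac K\kappa\sum_if_i\Big)\K .
$$
In the core this follows from $R(z_Q)\in V(z_Q)\K$. In the layer some $f_i$ equals $1$. For that index, $R^Q+\frac K\kappa e_i\in\frac K\kappa\K$ by (a) and \eqref{dirs}, and the claim follows because $0\in\K$.

By (b), \eqref{stream} and the bound on $Y_Q$, the vector $\tilde R-C_1\delta e_0$ differs from the left-hand side of the claim by at most $C'\delta(t)$, with $C'=C'(a,b,m)$. In view of \eqref{dirs}, the choice $C_1=(C'+1)/\kappa$ gives (ii).

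\textit{Step 4. The Casimir}. The function $\Phi$ is bounded and Lipschitz. By (b), \eqref{stream} and the bound on the volume of the layers,
\begin{equation}\label{riemann}
\Big|\int\Phi(\tilde\theta,\tilde V)\dif x-\sum_Q|Q_t|\,\Phi_Q\Big|\leq C\delta(t)\quad\text{for a.e. }t>t_*.
\end{equation}
At most $Cr_n^{-d}$ cells of generation $n$ meet a given time slice. Hence (d), \eqref{limit} and \eqref{sum} give, for a.e.\ $t$,
$$
\sum_Q|Q_t|\,\Phi_Q\leq\sum_Q|Q_t|\,H(z_Q)\leq\int H\dif x+C\delta(t)=H_0+C\delta(t).
$$
This is the first inequality in (iii). The second follows from \eqref{riemann}, \eqref{PhiQ} and \eqref{sum}, since the $n$-th generation has total measure at most $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sub}}
The function $\tilde h$ may vanish or be slightly negative at many times. We convert its accumulated positive part into a strict gain at all times. Let
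$$
\omega(t)=\int_{t_*}^te^{-s}h(s)\dif s,\qquad\bar\theta=\int\theta_0\dif x,\qquad\gamma=H_0-\eta(\bar\theta).
$$
By \eqref{tstar}, $\omega$ is bounded, non-decreasing and positive for $t>t_*$. The datum is not constant, since otherwise $h\equiv0$. Thus $\gamma>0$.

We apply Proposition~\ref{prop:smooth} with $\delta=\varepsilon\omega$, and define
$$
\sigma(t)=c_1\int_{t_*}^te^{-s}\max(\tilde h(s),0)\dif s\quad(t>t_*),\qquad\sigma(t)=0\quad(t\leq t_*),\qquad\varrho=1-\sigma .
$$
The small constants $c_1$ and $\varepsilon$ will be chosen in this order. The function $\tilde h$ is a.e.\ continuous and bounded independently of $\varepsilon$. So $\sigma'$ is a.e.\ continuous, and $\sigma\leq1/2$ for small $c_1$. By (iii), for small $\varepsilon$,
\begin{equation}\label{sigma}
\sigma\geq c_1(\omega-C\delta)\geq c_1\omega/2 .
\end{equation}
Let $\tau$ solve $\tau'=\varrho(\tau)$, $\tau(0)=0$. It is a bi-Lipschitz change of time, equal to the identity on $[0,t_*]$. We set
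$$
\breve\theta(t)=\bar\theta+\varrho\,(\tilde\theta-\bar\theta).
$$
Here and below, the right-hand sides are evaluated at time $\tau(t)$. Since $T\breve\theta=\varrho\,T\tilde\theta$ is divergence-free,
$$
\partial_t\breve\theta+\dv(\breve\theta\,T\breve\theta)=-\varrho^2\dv\tilde R-\varrho\,\sigma'(\tilde\theta-\bar\theta).
$$
The field $\nabla\Delta^{-1}\tilde\theta$ is continuous, because $\tilde\theta$ is bounded and weakly continuous in time. Choose $C_2=C_2(b,m)$ with $|\nabla\Delta^{-1}\tilde\theta|\leq\kappa C_2$, and put
$$
\breve R(t)=\varrho^2\Big(\tilde R+\frac{\sigma'}\varrho\big(\nabla\Delta^{-1}\tilde\theta+C_2e_0\big)\Big),\qquad
V^+=\tilde V+C_2\frac{\sigma'}\varrho .
$$
Then $(\breve\theta,\breve R)$ solves \eqref{RAS} and equals $(\theta,0)$ for $t<t_*$. For small $c_1$ we have $V^+\leq V_{\max}$. By (ii) and \eqref{dirs},
\begin{equation}\label{final1}
B_{\varrho^2\delta}(\breve R)\subset\varrho^2V^+\U .
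\end{equation}

Let $\alpha^+<\tilde\theta<\beta^+$ be the two atoms which define $\Phi(\tilde\theta,V^+)$, and set
$$
\alpha(t)=\bar\theta+\varrho(\alpha^+-\bar\theta),\qquad\beta(t)=\bar\theta+\varrho(\beta^+-\bar\theta).
$$
Then (S1) holds with $\alpha_-=a/4$ and $\beta_+=M$, and $\Var(\alpha,\beta;\breve\theta)=\varrho^2V^+$. So \eqref{final1} is the inclusion in (S2).

The weights of the two atoms have not changed. By convexity, $L(\alpha,\beta;\breve\theta)\leq\varrho\,\Phi(\tilde\theta,V^+)+\sigma\,\eta(\bar\theta)$. Since $\Phi$ is Lipschitz, there is $C_3$ independent of $c_1$ and $\varepsilon$ such that
$$
\int L(\alpha,\beta;\breve\theta)\dif x\leq\varrho\,(H_0-\tilde h+C_3\sigma')+\sigma\,\eta(\bar\theta)=H_0-\gamma\sigma+\varrho\,(C_3\sigma'-\tilde h).
$$
We fix $c_1\leq1/C_3$. Then $C_3\sigma'-\tilde h\leq\max(-\tilde h,0)\leq C\varepsilon\omega$ by (iii). Together with \eqref{sigma}, this gives for small $\varepsilon$
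$$
\int L(\alpha,\beta;\breve\theta)\dif x\leq H_0-\tfrac14\gamma c_1\,\omega(\tau(t))\quad\text{for a.e. }t>t_*.
$$
This is the inequality in (S2). Hence $(\breve\theta,\breve R,\alpha,\beta)$ is a strict subsolution. \qed

\appendix
\section{Weak-strong uniqueness}\label{sec:ws}

We include the relative entropy argument (cf.~\cite{Da,BDS}). It needs neither \eqref{ND} nor the monotonicity of $\eta''$.

\begin{prop}\label{prop:ws}
Let $\theta$ be an admissible weak solution. Then $\theta(t)\to\theta_0$ in $L^2$ as $t\to0$. If $\Theta$ is a Lipschitz solution on $[0,t_1]\times\T^d$ with the same datum, then $\theta=\Theta$ on $[0,t_1]$.
\end{prop}

\begin{proof}
On compact subsets of $(0,\infty)$, the function $\eta(y|s):=\eta(y)-\eta(s)-\eta'(s)(y-s)$ is comparable to $|y-s|^2$. By \eqref{adm} and weak continuity,
$$
\int\eta(\theta(t)|\theta_0)\dif x\leq-\int\eta'(\theta_0)(\theta(t)-\theta_0)\dif x\to0\quad\text{as }t\to0.
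$$
By the chain rule, $\Theta$ conserves all the Casimirs, so it takes values in $[a,b]$. Moreover, the Lipschitz function $\eta'(\Theta)$ is transported by $T\Theta$. We use it as a test function in the equation for $\theta$. Together with \eqref{adm}, this gives
$$
\int\eta(\theta|\Theta)(t)\dif x\leq-\int_0^t\!\!\int\theta\;T(\theta-\Theta)\cdot\nabla\eta'(\Theta)\dif x\dif s .
$$
As $\Theta\nabla\eta'(\Theta)$ is a gradient, the first factor $\theta$ can be replaced with $\theta-\Theta$. Since $T$ is bounded on $L^2$, we get $\|(\theta-\Theta)(t)\|_2^2\leq C\int_0^t\|\theta-\Theta\|_2^2\dif s$. Gr\"onwall's lemma finishes the proof.
\end{proof}

\end{document}
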